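\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Rh}{\mathcal{R}}
\newcommand{\Qh}{\mathcal{Q}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Bf}{\mathfrak{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
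\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{Conditions}[lemma]{Conditions}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{On non-rigid local systems and rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\section*{Introduction}

The logarithm sheaf of a curve or an abelian scheme is a universal deformation of the constant sheaf, and the polylogarithm is an extension built from it. Evaluated at rational points, they produce classes in Galois cohomology. Kings \cite{Ki} stresses a difference between the two cases. On a curve the polylogarithm has degree one and is again a lisse sheaf. On an abelian scheme of dimension $g$ it has degree $2g-1$. For $g>1$ its value at a point over a number field therefore lies in a group which vanishes rationally.

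On curves, lisse sheaves of this kind suffice to bound the rational points. This is the method of Kim \cite{Km}. The dimension inequality it needs was proved by Coates and Kim \cite{CK} for curves with CM Jacobian, and recently by Zehavi \cite{Ze} for all projective curves of genus $\ge2$ over $\Q$. In higher dimension one expects that a smooth projective variety with Zariski dense rational points has virtually abelian fundamental group (\cite{Ca}, \cite{JR}). The main known results are those of Faltings (\cite{Fa1}, \cite{Fa2}) and those obtained by the method of Lawrence and Venkatesh (\cite{LV}, \cite{LS}), which needs big monodromy and inequalities between Hodge numbers. Kantor \cite{Ka} and Corwin and Zehavi \cite{CZ} extended Kim's method to relative completions, with the dimension inequality depending on the Bloch--Kato conjecture.

Here we replace the logarithm sheaf by the deformations of an arbitrary local system of geometric origin, and obtain an unconditional result in every dimension (see theorem \ref{main}):

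\begin{quote}\em
Let $X$ be a smooth projective variety over a number field $k$. Suppose that $X$ carries an irreducible, positive dimensional family of semisimple complex local systems whose generic monodromy group is semisimple, and that one member of the family is of geometric origin. Then $X(k)$ is not Zariski dense in $X$.
\end{quote}

In particular, if $X(k)$ is dense, then every local system of geometric origin which stays irreducible on finite \'etale covers is rigid. No condition is imposed on Hodge numbers, on the type of the group, or on the Albanese variety. The geometric member may be reducible or trivial, so the case of curves is the Mordell conjecture over all number fields. We do not treat open varieties, or families without a geometric member.

The arguments of \cite{CK} and \cite{Ze} show that a second Galois cohomology group is small. In our situation this would require a weak Leopoldt conjecture for the stalks of the given local system, which is not available. Instead we show that the groups $H^2$ of a representation and of its Tate dual have asymptotically \emph{the same} dimension. By Poitou--Tate duality the global classes then fill at most half of the local cohomology, however large $H^2$ may be. The periods of a dense set of points fill more than half. Both statements come from the symplectic form on the deformation space.

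The first section defines the deformation sheaves. The second establishes three of their properties: the size of the monodromy, the symplectic form, and the Hodge numbers. The third proves the duality principle just mentioned, and is independent of the first two. In the last section we compare global classes with periods, prove the main theorem, and apply it to direct images of the logarithm sheaf of an abelian variety. As in \cite{CK} and \cite{Ze}, we express Galois cohomology through ranks of matrices over an Iwasawa algebra. The use of Faltings' finiteness lemma together with period maps is taken from \cite{LV}, and Ax--Schanuel theorems enter as they do in \cite{LV}, \cite{Hs} and \cite{Do}.

\section{Definition of the deformation sheaves}

This section attaches a system of lisse sheaves to a non-rigid local system of geometric origin.

We fix an odd prime $p$ and an isomorphism $\C_p\cong\C$, and write $\chi$ for the $p$-adic cyclotomic character. The coefficient field $E$ is a sufficiently large finite extension of $\Q_p$. For a graded space $V=\bigoplus_{n\ge0}V_n$ we put $\widehat V=\prod_nV_n$, and we denote by $V_{\le n}$ the quotient by the part of degree $>n$.

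\subsection{The relative completion}

For a finitely generated group $\Delta$, let $\Mf_N(\Delta)$ be the variety of semisimple $N$-dimensional representations up to isomorphism. An irreducible closed subvariety has a generic representation, defined over the algebraic closure of its function field. The Zariski closure of the image of this representation is the \emph{generic monodromy group}.

\begin{defn}
a) Let $X$ be a smooth variety over $\overline\Q\subset\C$. A complex local system on $X(\C)$ is {\em of geometric origin} if, on some dense open $X^\circ$, it is a direct summand of $\bigoplus_iR^if_*\C$ for a smooth projective $f:Y\to X^\circ$ over $\overline\Q$.

b) Let $H$ be a simple adjoint group of dimension $d$. A representation is {\em of type $H$} if the Zariski closure of its image is geometrically conjugate to $\operatorname{Ad}(H)\subset\mathrm{GL}_d$. An irreducible closed subvariety of $\Mf_d(\Delta)$ is of type $H$ if its generic representation is.
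\end{defn}

The main theorem will be reduced to the following situation.

\begin{Conditions}\label{cond}
\begin{itemize}
\item[a)] $X/\Q$ is smooth, projective and geometrically connected, $b\in X(\Q)$, and $\Delta=\pi_1(X(\C),b)$.
\item[b)] $\W$ is a finite sum of polarizable $\Q$-variations of Hodge structure on $X(\C)$. On a dense open $X^\circ\ni b$ it is a subvariation of $\bigoplus_iR^if_*\Q$, for a smooth projective $f:Y\to X^\circ$ over $\Q$, and the subsheaf $\W\otimes\Q_p$ is defined over $\Q$.
\item[c)] The algebraic monodromy group $R$ of $\W$ is connected, hence semisimple by \cite{De1}.
\item[d)] For some $H$, a subvariety of $\Mf_d(\Delta)$ of type $H$ and of positive dimension contains a representation which factors through $R$.
\end{itemize}
\end{Conditions}

Let $1\to U\to\Gh\to R\to1$ be the completion of $\Delta$ relative to $R$. It is the universal extension of $R$ by a pro-unipotent group which receives a Zariski dense homomorphism from $\Delta$ lifting the monodromy. The Galois group of $\Q$ acts on $\Gh_{\Q_p}$ through the base point $b$. We collect the known facts.

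\begin{lemma}\label{completion}
a) $\Oh(\Gh_{\Q_p})$ is a union of finite dimensional Galois representations, which are de Rham at $p$. There is a finite set of places $S\ni p,\infty$ such that the action factors through the Galois group $G_S$ with ramification in $S$, and such that representations of $\Gh\rtimes G_S$ give lisse sheaves on a smooth projective model of $X$ over $\Z[1/S]$.

b) The Hopf algebra $\Oh(\Gh_{\mathbb R})$ carries a mixed Hodge structure.

c) In both realizations $R$ has weight $0$, and the $n$-th graded piece of the lower central series of $\Lie U$ is pure of weight $-n$. The first piece is an inverse limit of subobjects of objects $W$ which carry a polarization with Galois equivariant realization $W\otimes W\to\Q_p(1)$.
\end{lemma}
\begin{proof}
Consider the representations with a filtration of bounded length whose graded pieces are sums of constituents of a fixed tensor construction on $\W$. Their matrix coefficients span a finite dimensional Galois stable space, and these spaces exhaust $\Oh(\Gh_{\Q_p})$. Petrov \cite{Pe} shows that every finite dimensional subrepresentation of the coordinate ring of the pro-algebraic fundamental group is de Rham. The closure of $\Delta$ in $\Gh(\Q_p)$ has an open pro-$p$ subgroup, so the existence of $S$ follows from the specialization theorem for fundamental groups. For b) see \cite{Ha} and \cite{Pr}.

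For c), the abelianization of $U$ is $\prod_VH^1(X,V)^\vee\otimes V_b$, where $V$ runs over the irreducible representations of $R$. Take for $W$ the finite sums of terms $H^1(X,\W')^\vee\otimes\W'_b$, with $\W'$ a pure tensor construction on $\W$. As $X$ is smooth and projective, these have weight $-1$ (\cite{De2}). They are polarized by the polarization of $\W'$ and the cup product on a complete intersection curve.
\end{proof}

Fix a Frobenius element at a prime outside $S$. The absolute values of its eigenvalues define an action $w$ of $\mathbb G_m$ on $\Gh_{\Q_p}$, which splits the weight filtration. We say \emph{degree $n$} for weight $-n$.

\subsection{The deformation sheaves}

Only finitely many points of $\Mf_d(\Delta)$ factor through $R$. Let $\mathcal T$ be the completion of the coordinate ring of $\Mf_d(\Delta)_E$ at these points. It is topologically generated by traces.

Let $e\ge1$ be the largest dimension of a subvariety of type $H$ through one of these points. Such a subvariety of dimension $e$ is the closure of the image of an irreducible component of $\Hom(\Delta,H)$, so there are finitely many. Let $\Bf$ be the finite set of their formal branches at these points. We choose $E$ so that all branches are geometrically irreducible. Equivalently, $\Bf$ is the set of primes of $\mathcal T$ of type $H$ and of maximal dimension.

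For $\beta\in\Bf$ let $\widehat A_\beta=\mathcal T/\beta$, with maximal ideal $\m$ and field of fractions $F_\beta$, and let $T:\Delta\to\widehat A_\beta$ be the universal character. Define
\[
\widehat\Eh_\beta:=\widehat A_\beta[\Delta]/\{x: T(xy)=0\text{ for all }y\}.
\]

\begin{lemma}\label{functorial}
a) $\widehat\Eh_\beta$ is a finite torsion free $\widehat A_\beta$-module, and $\widehat\Eh_\beta\otimes F_\beta$ is central simple of degree $d$. The maps $\Delta\to(\widehat\Eh_\beta/\m^n)^\times$ extend to $\Gh_E$.

b) Every automorphism of $\Gh_E$ permutes $\Bf$ and induces isomorphisms between the corresponding algebras $\widehat A_\beta$ and $\widehat\Eh_\beta$. The same holds over $\C$, also for conjugate linear automorphisms.

c) The action $w$ makes $\widehat A_\beta$ the completion of a finitely generated graded domain $A_\beta$ with $A_{\beta,0}=E$, and $\widehat\Eh_\beta$ the completion of a finite graded $A_\beta$-algebra $\Eh_\beta$ in degrees $\ge0$. The Galois action preserves the filtration by degree.
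\end{lemma}
\begin{proof}
a) The representation over $\overline F_\beta$ is irreducible, so the generic fiber is central simple with reduced trace $T$. The module $\widehat\Eh_\beta$ is contained in the dual of the lattice spanned by a basis taken from $\Delta$, hence is finite. By the Cayley--Hamilton identity the simple modules of $\widehat\Eh_\beta/\m^n$ are constituents of the representation at the closed point (\cite{Ch}). They factor through $R$, which gives the extension to $\Gh_E$.

We note a consequence. A polynomial function on $\widehat\Eh_\beta\otimes F_\beta$ has a multiple which is a polynomial over $\widehat A_\beta$ in the functions $T(\gamma\,\cdot)$. Modulo $\m^n$ this is a regular function on $\Gh_E$. Hence
\begin{equation}\label{closure}
\parbox{0.85\textwidth}{a polynomial function which vanishes on a Zariski dense subgroup of $\Gh(E)$ vanishes on $\Gh(K)$ for every finite $E$-algebra $K$.}
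\end{equation}

b) Let $\alpha$ be an automorphism. The character $T\circ\alpha$ of $\Delta$ factors through $R$ at the closed point, so it defines a map $\mathcal T\to\widehat A_\beta$. This map is surjective, because $\alpha(\Delta)$ is Zariski dense in $\Gh_E$. Its kernel has dimension $e$, and is of type $H$ by (\ref{closure}). So the kernel lies in $\Bf$. The isomorphism of the algebras $\widehat\Eh$ follows, since they are determined by the character on $\Gh(E)$. The proof over $\C$ is the same.

c) The algebras $\widehat A_\beta/\m^n$ and $\widehat\Eh_\beta/\m^n$ are generated by equivariant quotients of $\Oh(\Gh_E)^\vee$. They inherit a grading in degrees $\ge0$ and a Galois stable weight filtration. In degree $0$ the character factors through $R$, whose representations have no deformations. Thus $A_{\beta,0}=E$, and homogeneous generators of $\m$ have positive degree.
\end{proof}

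Put $\Eh=\prod_\beta\Eh_\beta$. The Galois group acts on the finite dimensional algebra $\Eh_{\le n}$, and $\Gh_E$ acts on it by left multiplication.

\begin{defn}
The $n$-th {\em deformation sheaf} $\Vh_n$ is the lisse $E$-sheaf on $X$ with stalk $\Eh_{\le n}$. We denote by $\Gh_n\subset\Eh_{\le n}^\times$ its geometric monodromy group, and by $\g\subset\Eh$ the graded Lie algebra with $\g_{\le n}=\Lie\Gh_n$.
\end{defn}

The groups $\Gh_n$ are connected, and $\Vh_n$ is a sheaf of free right $\Eh_{\le n}$-modules of rank one. Its stalk at $b$ is de Rham by lemma \ref{completion}. Hence $\Vh_n$ is a de Rham local system on $X_{\Q_p}$, by the theorem of Liu and Zhu \cite{LZ}.

\begin{rem}
Applied to the rank one local systems on an abelian variety, the same recipe gives the quotients of the rational logarithm sheaf of \cite{Ki} by powers of the augmentation ideal. In that case $\g$ is finite dimensional. In our case it is not.
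\end{rem}

\section{Properties of the deformation sheaves}

We show that the monodromy is large, construct a symplectic form on each branch, and use it to estimate the local invariants of $\g$.

\subsection{The size of the monodromy}

Let $M_\beta\subset\Eh_\beta$ be the $A_\beta$-span of the image of $\g$, and let $M=\prod_\beta M_\beta$.

\begin{lemma}\label{size}
$\widehat M_\beta\otimes F_\beta$ is a form of $\Lie H$, and $\kappa(x,y)=T(xy)$ is its Killing form. Moreover
\[
\dim M_{\le n}-\dim\g_{\le n}=O(n^{e-1}).
\]
In particular $\dim\g_{\le n}$ has order of magnitude $n^e$.
\end{lemma}
\begin{proof}
The Zariski closure of $\Delta$ over $F_\beta$ is a form of $H$. Applying (\ref{closure}) to the dual numbers shows that $\widehat M_\beta\otimes F_\beta$ lies in its Lie algebra. It is non-zero and stable under conjugation by $\Delta$, so it is the whole Lie algebra. Since $T$ is the character of the adjoint representation,
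\begin{equation}\label{traces}
T(x_1\cdots x_r)=\tr(\ad x_1\cdots\ad x_r\mid\widehat M_\beta\otimes F_\beta)\qquad(x_i\in\g).
\end{equation}

For the estimate we use the trace absorption of Razmyslov and Zubrilin (see \cite{KR}). Let $\mathcal U$ be the unital algebra generated by $\ad\g$. For $u_0,\dots,u_d\in\mathcal U$ and $v\in\g$ put
\[
f(y_1,\dots,y_d)=\sum_{\sigma\in S_d}\operatorname{sgn}(\sigma)\,u_0\ad(y_{\sigma1})\,u_1\cdots\ad(y_{\sigma d})\,u_d\,v .
\]
Let $\mathfrak j\subset\widehat\g$ be the closed span of the values of all such $f$ at elements $y_i\in\g$. Over $F_\beta$ the function $f$ is multilinear and alternating on a space of dimension $d$. Hence for $u\in\mathcal U$
\[
\sum_if(y_1,\dots,uy_i,\dots,y_d)=\tr(u)\,f(y_1,\dots,y_d).
\]
By (\ref{traces}), $\mathfrak j$ is a module over the closed subalgebra $A'\subset\prod_\beta\widehat A_\beta$ generated by the $T(x_1\cdots x_r)$. As $\Gh_n$ is connected, it lies in the unital algebra generated by its Lie algebra. So $A'$ contains $T(\Delta)$ and is the image of $\mathcal T$. The $\beta$ are distinct primes of the same dimension, so the total ring of fractions of $A'$ is $\prod_\beta F_\beta$.

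Fix $\beta$ and a basis $y_1,\dots,y_d\in\g$ of $\widehat M_\beta\otimes F_\beta$. By Burnside's theorem $\mathcal U$ spans the endomorphism algebra of this space. Hence every linear map of that algebra to itself is a combination of maps $a\mapsto uau'$ with $u,u'\in\mathcal U$. Use in the $i$-th slot of $f$ the map $a\mapsto\lambda_i(a)\cdot1$, where $\lambda_i(\ad y_j)=\delta_{ij}$. This exhibits $v$ as an $F_\beta$-linear combination of elements of $\mathfrak j$.

It follows that $\mathfrak j\supset\delta\widehat M$ for some $\delta\in A'$ which is non-zero in every $\widehat A_\beta$. This gives the estimate.
\end{proof}

\subsection{The symplectic form}

Let $C\subset X$ be a smooth complete intersection curve over $\Q$ through $b$, so that $\pi_1(C)\to\Delta$ is surjective. For a representation $\rho$ of $\Delta$ over a field, and derivations $\xi,\eta$ of that field, Goldman's form \cite{Go} is
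\begin{equation}\label{goldman}
\omega(\xi,\eta)=\big\langle\tr\big((\xi\rho)\rho^{-1}\cup(\eta\rho)\rho^{-1}\big),[C]\big\rangle .
\end{equation}
It defines a $2$-form on the irreducible locus of $\Mf_d(\Delta)$. By pull-back we get a $2$-form $\omega_\beta$ on each branch, with coefficients in $F_\beta$.

\begin{prop}\label{symplectic}
The form $\omega_\beta$ is non-degenerate, and $\sigma\omega_\beta=\chi(\sigma)\omega_{\sigma\beta}$ for $\sigma\in G_S$. It is a homogeneous rational form of degree $2$ on $\Spec A_\beta$.
\end{prop}
\begin{proof}
The $H$-character variety of $X$ is a closed subset $Z$ of the $H$-character variety of $C$. In the latter, the locus where the adjoint representation is irreducible is a hyperk\"ahler manifold (\cite{Hi}, \cite{Fj}). The Betti and Dolbeault complex structures generate its quaternionic structure, and (\ref{goldman}) is, up to a constant, the holomorphic symplectic form for the Betti structure.

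The set $Z$ is also constructible for the Dolbeault structure, since by \cite{Si} it is the image of the restriction map on moduli of Higgs bundles. So at the points of a dense open subset of its irreducible locus, $Z$ is a complex submanifold for both structures. There its tangent space is quaternionic, and $\omega$ is non-degenerate on it. A Zariski dense representation in $H$ is determined by its adjoint representation up to an automorphism of $H$. Hence the subvariety containing the branch $\beta$ is the generically finite image of a component of $Z$, and $\omega_\beta$ is non-degenerate.

A continuous derivation $\xi$ of $\widehat A_\beta$ lifts to a derivation $\tilde\xi$ of the central simple algebra $\widehat\Eh_\beta\otimes F_\beta$, uniquely up to an inner one. After multiplication by a denominator, $\tilde\xi$ preserves $\widehat\Eh_\beta$. Then $\gamma\mapsto\tilde\xi(\gamma)\gamma^{-1}$ is a continuous cocycle of the \'etale fundamental group of $C_{\overline\Q}$. Formula (\ref{goldman}) is the cup product of two such classes, with values in $H^2(C_{\overline\Q},\widehat A_\beta)=\widehat A_\beta(-1)$. This description is Galois equivariant, which gives the second claim.

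Finally, expand $\omega_\beta$ as a Laurent series of homogeneous rational forms. A power of the Frobenius element defining $w$ fixes $\beta$ and multiplies each term by its value under $\chi$. By weights only the term of degree $2$ can be non-zero.
\end{proof}

Let $\mathbf G_\beta$ be the algebraic group of graded automorphisms of $A_\beta$ which multiply $\omega_\beta$ by a scalar. We denote this scalar by $\chi$ as well. The stabilizer of $\beta$ in $G_S$ acts on $\gr\widehat A_\beta=A_\beta$ through $\mathbf G_\beta$, compatibly with $\chi$.

\begin{lemma}\label{tate}
Let $\mathbf T$ be a maximal torus of $\mathbf G_\beta$ over $\C_p$. Then a positive power of $\chi$ is a weight of $\mathbf T$ on $A_\beta\otimes\C_p$.
\end{lemma}
\begin{proof}
The weights form a finitely generated monoid, since $A_\beta\otimes\C_p$ is a domain. If the claim fails, there is a cocharacter $\lambda$ which is $\ge0$ on all weights and has $\langle\lambda,\chi\rangle<0$. Replace $\lambda$ by a large multiple and add the cocharacter defining the grading. Then $\lambda$ is positive on all weights of positive degree, and still $\langle\lambda,\chi\rangle<0$.

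Let $K$ be the field of fractions of $A_\beta\otimes\C_p$. The map $a\mapsto\lambda(t)a$ embeds $\widehat A_\beta$ in $K[[t]]$. The generic representation is absolutely irreducible with integral traces, so it is realized over $K'[[t^{1/m}]]$ for some $m$ and some finite $K'/K$. Let $\xi,\eta$ be derivations of $K/\C_p$, acting on coefficients. The right side of (\ref{goldman}) is a finite sum of traces of integral matrices. The left side is $t^{\langle\lambda,\chi\rangle}\omega_\beta(\xi,\eta)$. Hence $\omega_\beta=0$, a contradiction.
\end{proof}

\subsection{Hodge numbers and local invariants}

A cocycle $c$ with values in $\varprojlim\Gh_n(\C_p)$ \emph{twists} the Galois action on $\widehat\Eh$, $\widehat M$ and $\widehat\g$, by composing $\sigma$ with conjugation by $c(\sigma)$. The action on the rings $\widehat A_\beta$ does not change.

\begin{lemma}\label{local}
For every twisted action the following holds.

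a) If $\chi(\sigma)$ has infinite order, the generalized eigenspaces of $\sigma$ on $\Eh_{\le n}$ for roots of unity have total dimension $o(n^e)$. For the twist by a point of $X(\Q_p)$, the same is true for a linear power of the Frobenius $\varphi$ on $D_{\mathrm{pst}}(\Eh_{\le n})$.

b) The $(-1)$-eigenspace of complex conjugation on $\g_{\le n}$ has dimension $\frac12\dim\g_{\le n}+o(n^e)$.
\end{lemma}
\begin{proof}
We may pass to the associated graded.

a) Replace $\sigma$ by a power which fixes each $\beta$ and lies in the identity component of $\mathbf G_\beta$. By lemma \ref{tate} it has a homogeneous eigenvector $f\in A_\beta\otimes\C_p$ whose eigenvalue has infinite order. Let $V\subset\bigoplus_{j\le n}\Eh_{\beta,j}$ be the space in question. The spaces $V,fV,\dots,f^{m-1}V$ are independent and lie in degrees $\le n+m\deg f$. So $\dim V\le(1/m+o(1))\dim\Eh_{\beta,\le n}$ for every $m$. The same argument applies to $\varphi$. Indeed, over $\C_p$ the functor $D_{\mathrm{pst}}$ is isomorphic to the forgetful fiber functor, and a power of $\varphi$ is a tensor automorphism of it which has infinite order on $E(1)$.

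b) By lemma \ref{size} we may replace $\g$ by $M$. If complex conjugation exchanges two branches, its two eigenspaces on the sum of the corresponding $M_\beta$ have the same dimension. If it fixes $\beta$, it changes the sign of $\omega_\beta$, hence of some homogeneous $f\ne0$ in $A_\beta$. Multiplication by $f$ embeds each eigenspace of $M_\beta$ in the other.
\end{proof}

\begin{prop}\label{hodge}
There is $\delta>0$ such that for large $n$
\[
\dim D_{\dR}(\g_{\le n})/\Fil^0\ \ge\ \tfrac12\dim\g_{\le n}+\delta n^e .
\]
\end{prop}
\begin{proof}
We first show that $\g_j^\vee\cong\g_j(-j)$ for $j\ge1$. By lemma \ref{functorial} b), the kernel of $\Lie\Gh_\C\to\widehat\g_\C$ is stable under complex conjugation and under the torus defining the Deligne bigrading. It is therefore a real mixed Hodge substructure. By lemma \ref{completion} c) and iterated brackets, $\g_j=W_1/W_2$ for subspaces $W_2\subset W_1\subset W^{\otimes j}\otimes E$ which are Galois stable and become real Hodge substructures over $\C$. The polarization is non-degenerate on both. So $\g_j\cong W_1\cap W_2^\perp$ has a perfect equivariant pairing into $E(j)$.

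Normalize the Hodge--Tate weights so that $E(1)$ has weight $-1$. The weights $h$ of $\g_j$ are symmetric under $h\mapsto-j-h$, and $\Fil^0$ accounts for those with $h\ge0$. It remains to find at least a constant times $n^e$ weights with $-j<h<0$ and $j\le n$. By lemma \ref{size} we may look for them in one $M_\beta$.

The Hodge--Tate cocharacter lies in a maximal torus of $\mathbf G_\beta$. By lemma \ref{tate} there is $f\neq0$ in $A_\beta\otimes\C_p$ of degree $2m>0$ and weight $-m$. By finite generation, the weights of $M_{\beta,i}$ are $O(i+1)$. Put $t=\lfloor n/4m\rfloor$ and take $\varepsilon>0$ small. For $i\le\varepsilon n$ the weights of $M_{\beta,i}$ are then less than $mt$ in absolute value. So $f^tM_{\beta,i}$ has degree $j=2mt+i\le n$, and all its weights lie strictly between $-j$ and $0$. These spaces have total dimension of order $n^e$.
\end{proof}

\section{The duality principle}

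We compare the ranks of a matrix over an Iwasawa algebra on a graded module and on its dual. Both will be computed by one rank function on a simple artinian ring.

Let $A$ be a finitely generated, graded, geometrically integral $E$-algebra of dimension $e\ge1$ with $A_0=E$. Let $\Omega\ne0$ be a homogeneous rational $e$-form on $\Spec A$. Let $G$ be a compact group of graded $E$-automorphisms of $A$ which multiply $\Omega$ by scalars. It is a $p$-adic Lie group. From now on we extend scalars to $\C_p$ without changing the notation, and put $N_n=\dim A_{\le n}$.

\subsection{The ring of operators}

Let $\Dh$ be the graded algebra of operators on $A$ generated by $A$ and by the homogeneous derivations of positive degree which annihilate $\Omega$. Its graded pieces are finite dimensional and $G$-stable. With $\Lambda(G)=\Z_p[[G]]$ we can therefore form the crossed product
\[
\Rh(G):=\Dh\otimes_{\Z_p}\Lambda(G),\qquad gD=g(D)g,
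\]
in which $\Lambda(G)$ has degree $0$. It acts on $A$, and $\widehat\Rh(G)$ acts on each $A_{\le n}$. The formal adjoint with respect to $\Omega$ preserves $\Dh$ and commutes with $G$. For a continuous character $\psi:G\to\Z_p^\times$ we thus get a graded anti-automorphism of $\Rh(G)$ with
\begin{equation}\label{dagger}
f^\dagger=f,\qquad\xi^\dagger=-\xi,\qquad g^\dagger=\psi(g)g^{-1}
\end{equation}
for functions $f$, the above derivations $\xi$, and $g\in G$.

Choose a closed unit polydisc in the smooth locus of $\Spec A$, with coordinates $y_1,\dots,y_e\in A$. Then $A\subset\C_p\langle y\rangle$. Let $\Wh$ be the algebra of operators $\sum a_{\alpha\gamma}y^\alpha(p\partial)^\gamma$ with $a_{\alpha\gamma}\to0$. Its Gauss norm is multiplicative, with reduction a commutative polynomial ring $\overline{\mathbb F}_p[y,\zeta]$. So $\Wh$ is a domain.

It is noetherian for the same reason as a Tate algebra. Given a one-sided ideal, lift a Gr\"obner basis of its reduction. Each pass of the division algorithm by these lifts lowers the norm of the error by a fixed factor $<1$, so the lifts generate the ideal.

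Fix an open normal uniform subgroup $G_1\subset G$ so small that the logarithms of its elements, as derivations of $A$, have norm $\le|p|$ in $\Wh$. Exponentiation gives a homomorphism $\Rh(G_1)\to\Wh$ compatible with the actions on $A$.

Call $z\in(\Spec A)(\C_p)$ \emph{generic} if it lies on no proper subvariety defined over $E$. Generic points are Zariski dense and smooth, and have trivial stabilizer in $G$. Let $j^m_z:A\to J^m_z$ be the map to $m$-jets at $z$.

\begin{lemma}\label{density}
If $z$ is generic, the functions $g\mapsto j_z^m(gu)$ with $u\in A$ are dense in the space of continuous functions $G\to J^m_z$.
\end{lemma}
\begin{proof}
For $m=0$ these functions form a unital algebra which separates points, and Kaplansky's theorem \cite{Kp} applies. Given an open and closed $B\subset G$, choose $u$ whose function is at distance $<1$ from $1_B$. The $m$-jets of $u^{p^i}$ then tend to $1_B$, because $\binom{p^i}{l}\to0$ for $1\le l\le m$. So the closure of our algebra contains all $1_B$. It also surjects onto $J_z^m$ at each $g$, and the claim follows.
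\end{proof}

\begin{prop}\label{simple}
a) $\Rh(G)$ acts faithfully on $A$. Hence $\Rh(G_1)\subset\Wh$.

b) The non-zero homogeneous elements of $\Rh(G_1)$ form a left and right Ore set $\Sigma$ in $\Rh(G)$.

c) Let $\Qh(G)=\Sigma^{-1}\Rh(G)$, and let $\widehat\Qh(G)$ be the ring of Laurent series of its homogeneous elements. Then $\widehat\Qh(G_1)$ is a division ring and $\widehat\Qh(G)$ is simple artinian.
\end{prop}
\begin{proof}
a) Suppose that $\sum D_i\otimes\mu_i$ acts as zero, where the $\mu_i$ are linearly independent over $\Q_p$ and the $D_i$ have order $\le m$. At a generic $z$, each $D_i$ is a linear form on $J^m_z$, and
\[
\sum_i\int_GD_i\big(j^m_z(gu)\big)\,d\mu_i(g)=0\qquad(u\in A).
\]
By lemma \ref{density}, $\sum_iD_i(v)\mu_i=0$ for every jet $v$. The $\mu_i$ stay independent as $\C_p$-valued measures. So the $D_i$ vanish at all generic points, and are zero.

b) Let $a,a'\in\Sigma$. Choose a finite dimensional $G$-stable $\Q_p$-subspace $V_1\subset\Dh$ with $1\in V_1$ and $a,a'\in V_1\otimes\Lambda(G_1)$. Let $V_t$ be the span of the products of $t$ elements of $V_1$. An element of $V_t$ has order and degree $O(t)$, so it is determined by its values on monomials of length $O(t)$ in the generators of $A$. Its scalars are combinations of products of $t$ elements from a fixed finite set. Hence $\dim V_t$ grows polynomially, and $\dim V_{t+1}<2\dim V_t$ for some $t$.

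Now $V_t\otimes\Lambda(G_1)$ is a free left module of rank $\dim V_t$ over the noetherian domain $\Lambda(G_1)[1/p]$. So the map $(x,x')\mapsto xa-x'a'$ has a non-zero kernel. Taking a homogeneous component gives the left Ore condition in $\Rh(G_1)$, and (\ref{dagger}) gives the right one. Both pass to $\Rh(G)$, which is a crossed product of $\Rh(G_1)$ with $G/G_1$.

c) Every non-zero element of $\widehat\Qh(G_1)$ has an invertible lowest term, so this is a division ring. The ring $\widehat\Qh(G)$ is finite over it. By taking lowest terms, it suffices to show that a non-zero graded ideal of $\Qh(G)$ contains $1$.

Choose in such an ideal a homogeneous element with minimal non-empty support in $G/G_1$, normalized so that its identity component is $1$. By minimality it commutes with $A$, and so does each of its components. Suppose that the component $x$ at a non-trivial coset is non-zero. Write $x=a'^{-1}x'=x''a^{-1}$ with $a,a'\in\Sigma$ and with $x',x''\in\Rh(G)$ supported on that coset. Then
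\[
x'fa=a'fx''\qquad\text{for all }f\in A.
\]
Apply both sides to $u\in A$ and evaluate at a generic $z$. The left side is an integral over our coset and the right side an integral over $G_1$. For large $m$ both are continuous linear functions of $g\mapsto j^m_z(gf)$. By lemma \ref{density} we can let this function tend to $1_{G_1}$. We get $(a'x''u)(z)=0$. So $a'x''=0$ by a), a contradiction.
\end{proof}

\subsection{Ranks}

The next lemma reduces an operator to its symbol modulo $p$. This idea goes back to Ardakov and Wadsley \cite{AW} and Fu \cite{Fu}.

\begin{lemma}\label{kernel}
For $0\ne s\in\Wh$, the kernel of $s$ on $\bigoplus_{j\le n}A_j$ has dimension $o(N_n)$.
\end{lemma}
\begin{proof}
Attach to $u\in\C_p\langle y\rangle$ the null sequence $u_\alpha=((p\partial)^\alpha u)(0)$, for $\alpha\in\mathbb N^e$. Fix a monomial order. The \emph{exponent} of $u\ne0$ is the largest $\alpha$ for which $|u_\alpha|$ is maximal. By Gaussian elimination, a finite dimensional space has as many exponents as its dimension. Let $I_n$ be the set of exponents of $\bigoplus_{j\le n}A_j$.

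Fix $r$ and $i$, and let $I_n'$ consist of the $\alpha\in I_n$ with $\alpha_i<p^r$. Let $\epsilon_i$ be the $i$-th unit vector. Multiplication by $y_i^l/(p^ll!)$ replaces $u_\alpha$ by $\binom{\alpha_i}{l}u_{\alpha-l\epsilon_i}$. If $p^r\mid l$ and $\alpha_i<p^r$, then $\binom{\alpha_i+l}{l}$ is a unit, so the exponent $\alpha$ becomes $\alpha+l\epsilon_i$. For every $m$ we thus find $m$ disjoint translates of $I'_n$ in $I_{n+c}$, with $c$ independent of $n$. Hence $\#I'_n=o(N_n)$.

Scale $s$ to norm $1$ and translate $y$, so that the reduction satisfies $\bar s(0,\zeta)\ne0$. Let $\zeta^\gamma$ be its smallest monomial. Suppose that $\max|u_\alpha|=1$ and that $u$ has exponent $\alpha$. If $\alpha_i\ge\gamma_i$ for all $i$, then $(su)_{\alpha-\gamma}$ is a unit. So the exponent of an element of the kernel has $\alpha_i<\gamma_i$ for some $i$. There are $o(N_n)$ such exponents.
\end{proof}

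Embed $\widehat A$ in $\C_p\langle y\rangle[[t]]$ and $\widehat\Rh(G_1)$ in $\Wh[[t]]$ by multiplying the part of degree $j$ by $t^j$. Looking at lowest terms, lemma \ref{kernel} gives
\begin{equation}\label{small}
\dim\{u\in A_{\le n}:su\equiv0\bmod t^{n+1}\}=o(N_n)\qquad(0\ne s\in\Wh[[t]]).
\end{equation}
Let $\rk$ be the rank function for matrices over the simple artinian ring $\widehat\Qh(G)$, normalized by $\rk(1)=1$. For a matrix $P$ over $\widehat\Rh(G)$, let $r_n(P)$ be the rank of the linear map it induces between powers of $A_{\le n}$.

\begin{prop}\label{rank}
$r_n(P)=\rk(P)N_n+o(N_n)$.
\end{prop}
\begin{proof}
We begin with the lower bound. For a suitable $m\ge 1$ the number $m\rk(P)$ is an integer, and there are matrices $P_1,P_2$ over $\widehat\Qh(G)$ such that $P_1P^{\oplus m}P_2$ is the identity matrix of this size. Truncating $P_1$ and $P_2$ changes the product only in positive degrees. Now clear the denominators of $P_1$ on the left and of $P_2$ on the right. We get matrices over $\Rh(G)$ with
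\[
P_1'P^{\oplus m}P_2'=s\cdot1+\text{terms of higher degree},\qquad s\in\Sigma.
\]
By lemma \ref{kernel}, applied to lowest terms, the kernel of this matrix has dimension $o(N_n)$. Hence $m\,r_n(P)\ge m\rk(P)N_n-o(N_n)$.

Next we prove the upper bound when $P$ has entries in $\widehat\Rh(G_1)$. The ring $\Wh[[t]]$ is a noetherian domain. Its division ring of fractions and $\widehat\Qh(G_1)$ both embed in $\operatorname{Frac}(\Wh)((t))$, so $P$ has the same rank $r=\rk(P)$ over both. Choose $r$ independent rows. Every other row, multiplied on the left by some $s\ne0$ in $\Wh[[t]]$, is a left $\Wh[[t]]$-combination of these. Consider the vectors in the image of $P$ whose $r$ chosen coordinates vanish. Each of their other coordinates is killed by one of these $s$ modulo $t^{n+1}$. By (\ref{small}) we get $r_n(P)\le rN_n+o(N_n)$.

Finally let $P$ be arbitrary. A representation $\tau$ of $G/G_1$ gives a homomorphism $\tau_*$ from $\widehat\Qh(G)$ to matrices over $\widehat\Qh(G)$, which is scalar on $\widehat\Qh(G_1)$ and sends $g$ to $\tau(g)g$. A simple artinian ring has only one normalized rank function, so $\rk(\tau_*P)=\dim\tau\cdot\rk(P)$. For the regular representation $1\oplus\tau$, conjugation by the diagonal matrix of coset representatives turns $P\oplus\tau_*P$ into a matrix over $\widehat\Rh(G_1)$. The upper bound for $P\oplus\tau_*P$ and the lower bound for $\tau_*P$ give the upper bound for $P$.
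\end{proof}

\subsection{Comparison with the dual}

Let a profinite group $\Gamma$ act continuously on $\widehat A$ by filtered automorphisms which are defined over $E$ and multiply $\Omega$ by scalars. Let $G$ be its image in the automorphisms of $\gr\widehat A=A$. Let $M$ be a finitely generated, torsion free, graded $A$-module with a graded symmetric form $\kappa:M\times M\to A$ which is generically non-degenerate.

Suppose that $\Gamma$ acts semilinearly on $\widehat M$, preserving the filtration and $\kappa$. Suppose also that $\Gamma$ maps continuously into a finite dimensional $\Q_p$-subspace of each $\End(M_{\le n})$.

\begin{thm}[Duality principle]\label{duality}
Let $P$ be a matrix over $\Z_p[[\Gamma]]$ and $\psi:G\to\Z_p^\times$ a continuous character. Then the ranks of $P$ on $M_{\le n}$ and on $M_{\le n}^\vee\otimes\psi$ differ by $o(n^e)$.
\end{thm}
\begin{proof}
An element $\gamma\in\Gamma$ acts on $\widehat A$ as $\exp(\xi)g$, where $g\in G$ and $\xi$ is a series of homogeneous derivations of positive degree. Since $\Omega$ is homogeneous, $g$ multiplies it by the same scalar as $\gamma$. So all terms of $\xi$ annihilate $\Omega$. Thus $\gamma$ defines an element of $\widehat\Rh(G)$, and $\gamma^\dagger=\psi(\gamma)\gamma^{-1}$ by (\ref{dagger}).

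Choose homogeneous $x_1,\dots,x_l\in M$ which form a basis at the generic point. Define $\iota:A^l\to M$ by $\iota(a)=\sum a_jx_j$, and $\pi:M\to A^l$ by $\pi(x)=(\kappa(x_i,x))_i$. On the truncations, both have kernel and cokernel of dimension $o(n^e)$. The operator $\Theta(\gamma)=\pi\gamma\iota$ is the matrix over $\widehat\Rh(G)$ with entries
\[
\Theta(\gamma)_{ij}=\kappa(x_i,\gamma x_j)\,\gamma.
\]
By our finiteness assumption $\Theta$ extends linearly and continuously, degree by degree, to $\Z_p[[\Gamma]]$. By proposition \ref{rank}, the rank of $P$ on $M_{\le n}$ is $\rk(\Theta(P))N_n+o(n^e)$.

The matrix $P$ acts on $M_{\le n}^\vee\otimes\psi$ by the transpose of the action of a matrix $P'$ on $M_{\le n}$. Here $P'$ arises from $P$ by transposing and applying $\gamma\mapsto\psi(\gamma)\gamma^{-1}$. We have
\[
(\Theta(\gamma)_{ji})^\dagger=\psi(\gamma)\,\gamma^{-1}\,\kappa(x_j,\gamma x_i)=\psi(\gamma)\,\kappa(x_i,\gamma^{-1}x_j)\,\gamma^{-1}=\psi(\gamma)\,\Theta(\gamma^{-1})_{ij}.
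\]
So $\Theta(P')$ is the $\dagger$-transpose of $\Theta(P)$. As $\dagger$ extends to an anti-automorphism of $\widehat\Qh(G)$, the two matrices have the same rank.
\end{proof}

\section{The connection between deformations and rational points}

We now show that conditions \ref{cond} are incompatible with the density of rational points, and deduce the main theorem.

In sections \ref{secglobal} and \ref{secperiods} we assume conditions \ref{cond} and that $X(\Q)$ is Zariski dense. Choose a sequence $x_1,x_2,\dots$ in $X(\Q)$ which has only finitely many terms on each proper closed subvariety. Every infinite subsequence is then Zariski dense. Fix a non-principal ultrafilter on the indices. The words \emph{almost all} refer to it.

\subsection{The global classes}\label{secglobal}

A path from $b$ to $x_i$ gives a cocycle $c_i:G_S\to\varprojlim\Gh_n(E)$. The stalk of $\Vh_n$ at $x_i$ is $\Eh_{\le n}$ with the action $\rho_i(\sigma)=c_i(\sigma)\sigma$.

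The graded pieces of these stalks are quotients of tensor products of $\Vh_{0,x_i}$ with powers of one fixed representation. By the Hermite--Minkowski theorem, a single open normal subgroup of $G_S$ acts on all of them, and on $E(1)$, through pro-$p$ groups. Let $\Gamma$ be the quotient of $G_S$ in which this subgroup is replaced by its maximal pro-$p$ quotient. It is topologically finitely generated, and all our global representations factor through it.

\begin{lemma}\label{variety}
For each $n$ there is a geometrically irreducible affine $E$-variety $Z_n$ of continuous cocycles $\Gamma\to\Gh_n$ with the following properties.

a) Every dense open subset of $Z_n$ contains $c_i$ for almost all $i$. The truncation maps $Z_{n+1}\to Z_n$ are dominant.

b) The representations $\rho_y(\sigma)=y(\sigma)\sigma$ on $\Eh_{\le n}$, for $y\in Z_n$, form an algebraic family of modules over a finite dimensional quotient $B_n$ of $\Z_p[[\Gamma]]\otimes E$. The representation $B_n$ is de Rham at $p$.
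\end{lemma}
\begin{proof}
By Faltings' lemma \cite{Fa1}, the character of a representation of $G_S$ of given dimension over $E$ is determined by its values at a fixed finite set of Frobenius elements. For $\rho_i$ these values depend only on the reductions of $x_i$ at finitely many primes. So almost all $\rho_i$ have the same character, and we discard the others.

Let $B_n$ be the $E$-span of the image of a finitely generated dense subgroup of $\Gamma$ in $\prod_i\End(\Eh_{\le n})$. This algebra is finitely generated and satisfies a polynomial identity. Each word in the generators is killed by its characteristic polynomial, which does not depend on $i$. By Shirshov's theorem (see \cite{KR}), $B_n$ is finite dimensional. It is therefore closed, contains the image of $\Gamma$, and embeds in a finite sum of the $\rho_i$. In particular it is de Rham.

Let $Z_n$ be the smallest closed subset of the variety of algebra homomorphisms $B_n\to\End(\Eh_{\le n})$ which contains almost all $\rho_i$. The ultrafilter property gives irreducibility and a). The condition $\rho(\sigma)\sigma^{-1}\in\Gh_n$ is closed, so the points of $Z_n$ are cocycles.
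\end{proof}

For a closed point $y\in Z_n$, write $\g_y$ for $\g_{\le n}$ with the action twisted by $y$. Let $G_v$ be a decomposition group at $v$. Let $\ell_n$ be the generic value on $Z_n$ of the rank of
\[
H^1(G_S,\g_y)\to H^1(G_p,\g_y).
\]

\begin{prop}\label{half}
$\ell_n\le\frac12\dim\g_{\le n}+o(n^e)$.
\end{prop}
\begin{proof}
Write $h^i$ for $\dim H^i(G_S,-)$. By Poitou--Tate duality, the classes in $H^1(G_S,\g_y)$ which are locally trivial at $S$ form a space dual to the locally trivial part of $H^2(G_S,\g_y^\vee(1))$. By local duality the latter has dimension at least
\[
h^2(\g_y^\vee(1))-\sum_v\dim H^0(G_v,\g_y),
\]
where $v$ runs over the finite places in $S$. The Euler characteristic formula reads $h^1=h^0+h^2+\dim\g_y^-$. Hence for generic $y$
\begin{equation}\label{pt}
\ell_n\le\dim\g_y^-+\big(h^2(\g_y)-h^2(\g_y^\vee(1))\big)+h^0(\g_y)+\sum_v\dim H^0(G_v,\g_y).
\end{equation}

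The complex $R\Gamma(G_S,\Z_p[[\Gamma]])$ is perfect, has no cohomology above degree $2$, and commutes with change of coefficients (\cite{FK}, 1.6.5). Choose a finite presentation of its $H^2$, with $m$ generators and matrix $P$. Then for every representation $V$ of $\Gamma$
\[
h^2(V)=m\dim V-\operatorname{rank}(P\text{ on }V).
\]
So each term on the right of (\ref{pt}) is given by ranks of matrices which depend algebraically on $y$, and can be computed at the generic point of $Z_n$.

The union of the function fields of the $Z_n$ is countably generated over $E$, so it embeds in $\C_p$. This gives one cocycle $c$ with values in $\varprojlim\Gh_n(\C_p)$ which is generic at every level. Apply lemma \ref{local} to the twist by $c$. It shows that the first term of (\ref{pt}) is $\frac12\dim\g_{\le n}+o(n^e)$. Since $\chi$ has infinite image on each $G_v$, it also shows that the last two terms are $o(n^e)$.

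For the remaining term we compare the ranks of $P$ on $\g_{\le n}$ and on $\g_{\le n}^\vee(1)$. By lemma \ref{size} we may replace $\g$ by $M$. The module $\widehat M$ is a sum of modules induced from the $\widehat M_\beta$, on which the stabilizers $\Gamma_\beta$ act. On an induced module $P$ acts as a larger matrix over $\Z_p[[\Gamma_\beta]]$, which does not depend on the module. Now apply theorem \ref{duality} to $\Gamma_\beta$ and $M_\beta$, with $\Omega=\omega_\beta^{e/2}$ and $\psi=\chi$. Its hypotheses hold by lemma \ref{size}, proposition \ref{symplectic} and lemma \ref{variety} b). So this term is $o(n^e)$ too.
\end{proof}

\subsection{The periods}\label{secperiods}

Let $x_0\in X(\Q_p)$ be the limit of the $x_i$ along the ultrafilter. The sheaf $\Vh_n$ gives a filtered algebraic vector bundle $D_{\dR}(\Vh_n)$ with flat connection on $X_E$. On a small closed polydisc around $x_0$, parallel transport of the filtration defines an analytic period map $\Phi_n$ to a flag variety of $D_{\dR}(\Vh_{n,x_0})$. The polydisc depends on $n$, but it contains almost all $x_i$. Let $\Pi_n$ be the smallest closed subvariety which contains $\Phi_n(x_i)$ for almost all $i$.

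\begin{prop}\label{lower}
$\dim\Pi_n\ge\dim D_{\dR}(\g_{\le n})/\Fil^0-\dim X$.
\end{prop}
\begin{proof}
Apply $D_{\dR}$ to the sheaf of algebras with stalk $\Oh(\Gh_n)$, on which $\Delta$ acts by left translation. This gives a flat principal bundle $\Ph\to X_E$ under the group $\Gh_n^{\dR}=\Spec D_{\dR}(\Oh(\Gh_n))$, which is a form of $\Gh_n$. The bundle $D_{\dR}(\Vh_n)$ is associated to $\Ph$.

We claim that the differential Galois group $G'$ of $\Ph$ is all of $\Gh_n^{\dR}$. On $X^\circ$, the connection attached to $\bigoplus R^if_*\Q_p$ is the Gauss--Manin connection (\cite{Sc}, \cite{DLLZ}). By regularity, its differential Galois group has the same dimension as the algebraic monodromy group. It therefore contains the identity component of the de Rham form of that group. Hence $G'$ maps onto the connected reductive quotient of $\Gh_n^{\dR}$. So $\Gh_n^{\dR}/G'$ is homogeneous under a unipotent group, and is affine. Its regular functions are the horizontal functions on $\Ph$. By the comparison theorem \cite{Sc} for $H^0$, these are $D_{\dR}(\Oh(\Gh_n)^\Delta)=E$. This proves the claim.

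We use the Ax--Schanuel theorem of \cite{BCFN}, theorem A. It applies to a flat principal bundle with full Galois group $G'$, provided that no proper analytic subgroup of $G'$ is Zariski dense. It says that if the intersection of an algebraic subvariety $V$ with a horizontal leaf has an analytic component with Zariski dense projection to the base, then $\dim V\ge\dim G'$. The proviso holds here. A Zariski dense analytic subgroup contains the derived group, and the abelianization of $\Gh_n^{\dR}$ is a vector group, because $R$ is semisimple.

Fix a frame $q_0\in\Ph$ above $x_0$. Let $V$ be the variety of frames $q$, above any point $x$, with $q_0q^{-1}\Fil_x\in\Pi_n$. The stabilizer of $\Fil_x$ has Lie algebra $\Fil^0$ of the adjoint bundle, whose rank is constant. So
\[
\dim V\le\dim X+\dim\Pi_n+\dim\Fil^0D_{\dR}(\g_{\le n}).
\]
The analytic set $\Phi_n^{-1}(\Pi_n)$ has finitely many irreducible components. One of them contains infinitely many $x_i$, so its formal germ at a smooth point is Zariski dense in $X$. The horizontal section through $q_0$ maps this germ into $V$. Via $\C_p\cong\C$ it lies in the completion of the intersection of $V$ with a complex leaf. Some component of this intersection therefore has dense projection, and $\dim V\ge\dim\g_{\le n}$.
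\end{proof}

\begin{prop}\label{upper}
$\dim\Pi_n\le\ell_n+o(n^e)$.
\end{prop}
\begin{proof}
By Shimizu's theorem \cite{Sh} (see also \cite{BS}, \S3), $\Vh_n$ becomes horizontal semistable near $x_0$ over a finite extension $L/\Q_p$. Thus for $x$ near $x_0$ there is an isomorphism of $\varphi$-modules
\[
D_{\st,L}(\Vh_{n,x})\cong D_0:=D_{\st,L}(\Vh_{n,x_0})
\]
which induces parallel transport. Enlarge $L$ so that $B_n$ and $\Eh_{\le n}$ are semistable over it. The isomorphism is linear over $D_{\st,L}(\Eh_{\le n})$, because parallel transport is.

We work with points over $\overline E$. Let $Z^\circ\subset Z_n$ be a smooth dense open subset on which the localization map has rank $\ell_n$ and $s=\dim H^0(G_p,\g_y)$ is constant. Let $I$ be the set of pairs $(y,\mathfrak f)$, with $y\in Z^\circ$ and $\mathfrak f$ a flag, such that $D_{\st,L}(\rho_y)$ is isomorphic to $(D_0,\mathfrak f)$ as a filtered $\varphi$-module over $D_{\st,L}(\Eh_{\le n})$. It contains $(c_i,\Phi_n(x_i))$ for almost all $i$.

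Every $\rho_y$ is a quotient of a power of $B_n$, so its periods lie in one finite dimensional subspace of $B_{\st}$. Therefore $D_{\st,L}(\rho_y)$ and its filtration are cut out of a fixed finite dimensional space by linear equations which depend algebraically on $y$. Hence $I$ is constructible.

The fiber of $I$ over $y$ lies in one orbit of the automorphism group of the $\varphi$-module $D_0$ over $D_{\st,L}(\Eh_{\le n})$. This is the group of units in the $\varphi$-invariants of $D_{\st,L}$ of the twist of $\Eh_{\le n}$ by $x_0$. By lemma \ref{local} a) we get
\begin{equation}\label{incidence}
\dim I\le\dim Z_n+o(n^e).
\end{equation}

Now consider the morphism which sends $(h,y)\in\Gh_n\times Z^\circ$ to the values of the cocycle $h\,y(\sigma)\,\sigma(h)^{-1}$ on finitely many topological generators of $G_p$. By lemma \ref{variety} b), tangent vectors to $Z_n$ at $y$ are continuous cocycles of $G_S$ in $\g_y$. So the differential has rank at most $(\dim\Gh_n-s)+\ell_n$, and every fiber has dimension at least $\dim Z_n+s-\ell_n$. The projection of such a fiber to $Z^\circ$ has fibers of dimension $s$. Hence for each $y\in Z^\circ$, the points of $Z^\circ$ which are cohomologous to $y$ on $G_p$ form a set of dimension at least $\dim Z_n-\ell_n$.

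Every non-empty fiber of $I$ over the flag variety contains such a set. By (\ref{incidence}), the image of $I$ in the flag variety has dimension at most $\ell_n+o(n^e)$. Its closure contains $\Pi_n$.
\end{proof}

\begin{cor}\label{notdense}
Under conditions \ref{cond}, $X(\Q)$ is not Zariski dense.
\end{cor}
\begin{proof}
Otherwise propositions \ref{hodge}, \ref{lower}, \ref{upper} and \ref{half} give
\[
\tfrac12\dim\g_{\le n}+\delta n^e-\dim X\le\dim\Pi_n\le\tfrac12\dim\g_{\le n}+o(n^e),
\]
which is false for large $n$.
\end{proof}

\subsection{Non-density of rational points}

\begin{thm}\label{main}
Let $X$ be a smooth, projective, geometrically connected variety over a number field $k\subset\C$. Let $\Mf\subset\Mf_N(\pi_1(X(\C)))$ be an irreducible closed subvariety of positive dimension such that
\begin{itemize}
\item[a)] the identity component of its generic monodromy group is semisimple,
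\item[b)] some point of $\Mf$ is of geometric origin.
\end{itemize}
Then $X(k)$ is not Zariski dense in $X$.
\end{thm}
\begin{proof}
Suppose that $X(k)$ is dense. We construct a variety with dense rational points which satisfies conditions \ref{cond}, contradicting corollary \ref{notdense}.

Let $\rho$ be the generic representation of $\Mf$ and $\rho_0$ the geometric point. That $\Mf$ has positive dimension means that some eigenvalue of some $\rho(\gamma)$ is non-constant. This persists on subgroups of finite index. By the Chevalley--Weil theorem we may pass to a finite \'etale cover and enlarge $k$. So we may assume that the generic monodromy group is connected.

The weights of a semisimple group are rational combinations of its roots. Hence for some simple adjoint quotient $H$, the adjoint representation $\rho_H$ has a non-constant eigenvalue. It defines a subvariety of type $H$ and of positive dimension. Since $\rho_H$ is a direct summand of $\End(\rho)$, it specializes, along a place centered at $\rho_0$, to a summand of $\End(\rho_0)$. So this subvariety contains a point $\rho_1$ of geometric origin.

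The Zariski closure of the rational points of the Weil restriction of $X$ to $\Q$ has an irreducible component which dominates $X$ over $\overline\Q$. This component is geometrically irreducible, since its rational points are dense. Let $X'/\Q$ be a projective resolution of it. The image of $\pi_1(X'(\C))$ in $\pi_1(X(\C))$ has finite index. So our subvariety pulls back to one of type $H$ and of positive dimension, and $\rho_1$ stays of geometric origin. Replace $X$ by $X'$.

Choose $f:Y\to X^\circ$ for $\rho_1$. After shrinking $X^\circ$ and forgetting the field of definition of $Y$, we may regard $f$ as defined over $\Q$. Let $\W$ be the largest local subsystem of $\bigoplus R^if_*\Q$ which extends to $X(\C)$. It consists of the invariants of the kernel of $\pi_1(X^\circ)\to\pi_1(X)$. So it is Galois stable, and is a sum of isotypic components. It is therefore a subvariation of Hodge structure (\cite{De1}), and it extends to $X(\C)$ as a variation because its local monodromy is trivial. The representation $\rho_1$ factors through its monodromy group $R$.

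Finally, the kernel of $\pi_1(X)\to\pi_0(R)$ defines a finite \'etale torsor over $X$. By the Chevalley--Weil theorem one of its twists has dense $\Q$-points. This twist satisfies conditions \ref{cond}.
\end{proof}

\begin{cor}\label{rigid}
Let $X/k$ be smooth, projective and geometrically connected, with $X(k)$ Zariski dense. Let $\rho_0$ be a local system of geometric origin which stays irreducible on all connected finite \'etale covers. Then $\rho_0$ is isolated among the local systems with the same determinant.
\end{cor}
\begin{proof}
Otherwise $\rho_0$ lies on an irreducible $\Mf$ of positive dimension with constant determinant. This determinant has finite order (\cite{De1}). The generic representation is irreducible on every subgroup of finite index, since $\rho_0$ is. So the identity component of its monodromy group acts irreducibly with determinant $1$, and is semisimple. This contradicts theorem \ref{main}.
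\end{proof}

\begin{rem}
a) The hypotheses of theorem \ref{main} are geometric, so the conclusion holds over every finite extension of $k$. Rank one local systems on abelian varieties show that a) cannot be dropped.\\
b) For a curve of genus $\ge2$, take for $\Mf$ the $\mathrm{SL}_2$-character variety, which contains the trivial local system. This recovers Faltings' theorem. From \cite{Fa1} we have used only the lemma on Frobenius traces.
\end{rem}

\subsection{Direct images of the logarithm sheaf}

Let $\mathcal A$ be an abelian variety, and let $\mathbb L_\theta$ be the rank one local system attached to a character $\theta$ of $\pi_1(\mathcal A)$. The logarithm sheaf is the completion of this family at $\theta=1$. For a family $f$ of subvarieties of $\mathcal A$, the direct images $R^if_*\mathbb L_\theta$ deform a local system of geometric origin, and their monodromy need no longer be abelian. We work out one case.

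Let $\mathcal A$ be an abelian threefold over $\overline\Q$. Take a general net $\mathbb P^2$ in the linear system of a sufficiently high power of an ample line bundle. Let $D\subset\mathbb P^2$ be the discriminant curve, and let $f$ be the family of smooth surfaces over $\mathbb P^2\smallsetminus D$. Let $X$ be the normalization of $\mathbb P^2$ in the smallest connected \'etale cover of $\mathbb P^2\smallsetminus D$ on which $R^2f_*\Z/3\Z$ is constant.

\begin{cor}
$X$ is a smooth projective surface, and $X(k)$ is not Zariski dense for any number field $k$ over which it is defined.
\end{cor}
\begin{proof}
The curve $D$ is irreducible and has only nodes and cusps. By Zariski's theorem, $\pi=\pi_1(\mathbb P^2\smallsetminus D)$ is the fundamental group of the complement of the discriminant in the full linear system. It is generated by meridians, which are all conjugate. By the Picard--Lefschetz formula a meridian acts on $R^2f_*\mathbb L_\theta$ as a reflection of order $2$.

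The local monodromy groups of $R^2f_*\Z$ are the Weyl groups of type $A_1$, $A_1\times A_1$ and $A_2$, and they inject modulo $3$. So $X\to\mathbb P^2$ is locally the quotient map of $\C^2$ by one of these groups. Hence $X$ is smooth, and all $R^2f_*\mathbb L_\theta$ extend to $X$.

The character of $\sum_i(-1)^iR^if_*\mathbb L_\theta$ is a regular function of $\theta$. By weak Lefschetz and duality, only $i=2$ contributes for $\theta\ne1$. For $\theta=1$ we get the vanishing cohomology plus $15-12+2=5$ trivial summands. So the closure $\Mf$ of this family contains a point of geometric origin.

The smooth locus of the full discriminant is open in the conormal variety, which is a projective bundle over $\mathcal A$. Any $h\in\pi_1(\mathcal A)$ is therefore traced out by the node along some loop in this locus. A nearby loop in the complement multiplies the vanishing cycle by $\pm\theta(h)^{\pm1}$. Thus $\dim\Mf>0$.

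In the generic representation of $\pi$, the reflections act non-trivially on a single irreducible constituent, and the determinant is $\pm1$. Suppose that the identity component of the monodromy group has a non-trivial central torus. This torus has several weight spaces in that constituent, and they are permuted transitively. Some reflection moves one of them, so they are lines. Then the monodromy is virtually abelian, generically and hence at $\theta=1$. But the vanishing cohomology has a non-zero $(2,0)$-part, so its monodromy is Zariski dense in the orthogonal group (\cite{De2}, 4.4). This contradiction shows that theorem \ref{main} applies.
\end{proof}

\end{document}
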